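\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\RT}{\mathrm{RT}}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\De}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bF}{\mathbb{F}}

\title{The Ramsey-Tur\'an threshold of the octahedron\\ and an infinite hierarchy of phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sudakov proved that an $n$-vertex graph with independence number $ne^{-\omega(n)\sqrt{\log n}}$ has $o(n^2)$ edges if it contains no $K_4$, and also if it contains no octahedron $K_{2,2,2}$. For $K_4$, Fox, Loh and Zhao showed that the exponent $1/2$ is best possible. We locate the phase transition for the octahedron, and it is at a different place: at independence number $n\exp(-(\log n)^{1/3+o(1)})$. Above this threshold there are octahedron-free graphs with $(1/16-o(1))n^2$ edges, and below it every octahedron-free graph has $o(n^2)$ edges.

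More generally, we count copies of $K_s$ in graphs that do not contain the complete $(s+1)$-partite graph $K_{2,\ldots,2}$. Here the transition is at $n\exp(-(\log n)^{1/(s+1)+o(1)})$, so generalized Ramsey-Tur\'an problems have phase transitions on infinitely many different scales. Our bounds extend to polynomially small independence ratios. For example, the maximum number of edges in an octahedron-free graph with independence number $n^{1-\delta}$ is $n^{2-\delta^{3/2+o(1)}}$, where the $o(1)$ term tends to zero with $\delta$.
\end{abstract}

\section{Introduction}
The extremal graphs in Tur\'an's theorem consist of a few large independent sets. Ramsey-Tur\'an theory, which goes back to Erd\H os and S\'os~\cite{ES}, asks what happens when such sets are not allowed. Let $\RT(n,H,m)$ be the largest number of edges in an $H$-free graph $G$ with $n$ vertices and $\al(G)\le m$. Szemer\'edi~\cite{Sz} and Bollob\'as and Erd\H os~\cite{BE} proved the upper and the lower bound in $\RT(n,K_4,o(n))=(1/8+o(1))n^2$, and Erd\H os, Hajnal, S\'os and Szemer\'edi~\cite{EHSS} extended this to all even cliques. We refer to~\cite{SS} for a survey.

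A finer question is how small $m$ has to be before the quadratic term disappears. It is convenient to write $m=ne^{-M}$. Sudakov~\cite{Su} and Fox, Loh and Zhao~\cite{FLZ} proved, respectively, that
\begin{equation}\label{eq-K4}
\RT(n,K_4,ne^{-M})=
\begin{cases}
o(n^2) & \text{if } M/\sqrt{\log n}\to\infty,\\
(1/8-o(1))n^2 & \text{if } M\to\infty \text{ and } M=o\big(\sqrt{\log n/\log\log n}\big).
\end{cases}
\end{equation}
Thus $K_4$ has a \emph{phase transition} at $M=(\log n)^{1/2+o(1)}$. Phase transitions for larger cliques were studied by Balogh, Hu and Simonovits~\cite{BHS}.

In this paper we locate the phase transition for the octahedron, and for a sequence of graphs that generalize it.

\subsection{The octahedron}
Erd\H os, Hajnal, S\'os and Szemer\'edi~\cite{EHSS} showed that $\RT(n,K_{2,2,2},o(n))\le (1/8+o(1))n^2$ and asked whether this function is $o(n^2)$. The question is repeated in~\cite{BL,LRSS,SS,Su}. R\"odl~\cite{Ro} modified the Bollob\'as-Erd\H os graph so that it avoids $K_{3,3,3}$ as well as $K_4$. In the other direction, Sudakov~\cite{Su} proved the first line of~\eqref{eq-K4} for every graph whose vertex set can be split into two induced forests, and the octahedron is such a graph. So the transition for the octahedron could have been anywhere between bounded $M$ and $M=(\log n)^{1/2+o(1)}$. Our first result shows that it is at neither end of this range.

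\begin{theorem}\label{thm-oct}
Let $M=M(n)$.
\begin{enumerate}[label=(\roman*)]
\item If $M/(\log n)^{1/3}\to\infty$, then $\RT(n,K_{2,2,2},ne^{-M})=o(n^2)$.
\item If $M=o\big((\log n)^{1/3}/(\log\log n)^{2/3}\big)$, then $\RT(n,K_{2,2,2},ne^{-M})\ge (1/16-o(1))n^2$.
\end{enumerate}
\end{theorem}

Part~(i) improves Sudakov's theorem for the octahedron. Part~(ii) shows that the new exponent $1/3$ is best possible, and in particular that the answer to the question from~\cite{EHSS} is negative. As in~\eqref{eq-K4}, the two ranges of $M$ are separated by a power of $\log\log n$.

\subsection{A generalized Ramsey-Tur\'an problem}
Balogh, Liu and Sharifzadeh~\cite{BLS} introduced the function $\RT(F,H,m)$, the largest number of copies of $F$ in an $H$-free graph $G$ with $n$ vertices and $\al(G)\le m$. For cliques $F$ and $H$ and $m=o(n)$, their work was continued by Balogh, Magnan and Palmer~\cite{BMP} and by Gao, Jiang, Liu and Sankar~\cite{GJLS}. It was also shown in~\cite[Section~5.3]{BLS} that these functions have phase transitions. The arguments there, like those of~\cite{BHS}, show that a transition has taken place by the time $M$ exceeds $(\log n)^{1-1/r}$, for a suitable $r$. They do not show that transitions occur on different scales. Our second result does.

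For $s,t\ge 2$, let $H_{s,t}=K_{2,t,\ldots,t}$ be the complete $(s+1)$-partite graph with one class of size $2$ and $s$ classes of size $t$. Thus $H_{2,2}$ is the octahedron, and $H_{s,2}$ is $K_{2s+2}$ with a perfect matching removed.

\begin{theorem}\label{thm-hier}
Fix $s,t\ge 2$, and let $M=M(n)$.
\begin{enumerate}[label=(\roman*)]
\item If $M/(\log n)^{1/(s+1)}\to\infty$, then $\RT(K_s,H_{s,t},ne^{-M})=o(n^s)$.
\item If $M=o\big((\log n)^{1/(s+1)}/(\log\log n)^{s/(s+1)}\big)$, then
\[
\RT(K_s,H_{s,t},ne^{-M})\ge \big(2^{-s(s-1)}-o(1)\big)\Big(\frac ns\Big)^s.
\]
\end{enumerate}
\end{theorem}

Theorem~\ref{thm-oct} is the case $s=t=2$. Beyond the transition, we determine the rate of decay up to a logarithmic factor in the exponent.

\begin{theorem}\label{thm-range}
For all $s,t\ge 2$ there are $c,C>0$ such that the following holds for large $n$. If $1\le M\le c\log n$ and $R=(\log n)/M$, then
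\[
n^s\exp\big(-C-CMR^{-1/s}\log R\big)\le \RT(K_s,H_{s,t},ne^{-M})\le n^s\exp\big(1-cMR^{-1/s}\big).
\]
\end{theorem}

For instance, there are absolute constants $c,C>0$ such that, for every small $\delta>0$ and all large $n$,
\[
n^{2-C\delta^{3/2}\log(1/\delta)}\le \RT(n,K_{2,2,2},n^{1-\delta})\le n^{2-c\delta^{3/2}}.
\]

Here is the reason for the exponents. Suppose that the octahedron-free graph $G$ is dense between two sets $X$ and $Y$, and that $G[X]$ and $G[Y]$ have maximum degrees $D_X$ and $D_Y$. A set can be shrunk by a constant factor about $M$ times before it is as small as $\al(G)$. Hence we may pass to subsets in which one more shrinking lowers the logarithm of the maximum degree by only an $O(1/M)$ fraction. A counting argument then shows that $\log D_X$ and $\log D_Y$ are both $\Omega(M^2)$, and that their ratio is $\Omega(M)$ one way or the other. Therefore $\log n=\Omega(M^3)$. With $s$ sets in place of two we need $s$ separated scales, and $\log n=\Omega(M^{s+1})$.

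Our construction has exactly this separation of scales. It starts from $s$ Bollob\'as-Erd\H os type graphs of very different dimensions, and links them by labels that are Reed-Solomon codewords~\cite{RS}, that is, polynomials of small degree. The use of the sphere is due to Bollob\'as and Erd\H os~\cite{BE}, and our choice of its dimension follows Fox, Loh and Zhao~\cite{FLZ}. Random sparsification inside the classes was used in this context by R\"odl~\cite{Ro}. The passage to subsets in the upper bound is in the spirit of the degree regularization of Erd\H os and Simonovits~\cite{ErSi}.

\medskip

\noindent\textbf{Organization.} Section~\ref{sec-pre} collects the standard facts that we need. The lower bounds in Theorems~\ref{thm-hier} and~\ref{thm-range} are proved in Section~\ref{sec-lower}, and the upper bounds in Section~\ref{sec-upper}.

\medskip

\noindent\textbf{Notation.} Logarithms are natural. We write $k_s(G)$ for the number of copies of $K_s$ in $G$, $N(v)$ for the neighborhood of $v$, and $\De(U)$ for the maximum degree of $G[U]$. The \emph{density} of a subset of a finite set is its relative size. A Ramsey-Tur\'an function is zero if no graph satisfies its conditions.

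\section{Preliminaries}\label{sec-pre}
Let $\sigma$ be the uniform probability measure on the unit sphere $\bS^{d-1}\subseteq\mathbb{R}^d$. Distances are Euclidean.

\begin{lemma}\label{lem-sphere}
There is an absolute constant $C_0$ such that the following hold for all $d\ge3$, $u\in \bS^{d-1}$, $h>0$ and $0<\rho<1$.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $\sigma\{y:\langle u,y\rangle\ge h\}\le 2e^{-h^2d/2}$.
\item\label{S2} $\sigma\{y:\langle u,y\rangle\ge h\}\ge (1-h\sqrt d)/2$.
\item\label{S3} Every closed set $A\subseteq\bS^{d-1}$ with $\sigma(A)>2e^{-\rho^2d/2}$ contains points $z,z'$ with $|z+z'|\le 2\rho$.
\item\label{S4} For every integer $N\ge (C_0/\rho)^d$, the sphere can be partitioned into $N$ cells of equal measure, each of diameter at most $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
By concentration of measure~\cite[Theorem~14.1.1]{Ma}, the $h$-neighborhood of a set of measure at least $1/2$ has measure at least $1-2e^{-h^2d/2}$. Applied to a hemisphere, this gives~\ref{S1}. It also shows that the $\rho$-neighborhood of the set $A$ in~\ref{S3} has measure more than $1/2$. That neighborhood therefore contains two antipodal points, which gives~\ref{S3}. The density function of $\langle u,y\rangle$ is at most $\sqrt{d/(2\pi)}$, and~\ref{S2} follows. For~\ref{S4}, see~\cite{FS} or~\cite[Section~2]{LRSS}.
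\end{proof}

The next lemma is the convexity argument of K\H ov\'ari, S\'os and Tur\'an~\cite{KST} and Erd\H os~\cite{Er64}. It follows from $r$ applications of Jensen's inequality, one for each $Z_i$.

\begin{lemma}\label{lem-box}
Let $\mathcal E\subseteq Z_1\times\dots\times Z_r\times Z$ have density at least $\beta$. Choose $z\in Z$ and $z_{i,1},\ldots,z_{i,t}\in Z_i$, for $i\in[r]$, uniformly and independently. Then, with probability at least $\beta^{t^r}$, we have $(z_{1,l_1},\ldots,z_{r,l_r},z)\in\mathcal E$ for all $l_1,\ldots,l_r\in[t]$.
\end{lemma}

We also use Chernoff's bound: a binomial random variable with mean at least $\mu$ is less than $(1-\eta)\mu$ with probability at most $e^{-\eta^2\mu/2}$. Finally, greedy coloring shows that every nonempty $U\subseteq V(G)$ satisfies
\begin{equation}\label{eq-greedy}
\De(U)\ge |U|/\al(G)-1.
\end{equation}

\section{Proof of the lower bounds}\label{sec-lower}
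Since $H_{s,2}\subseteq H_{s,t}$, we only need to construct $H_{s,2}$-free graphs. For $0<\eta\le 1/2$ and an integer $T\ge1$, let
\[
p=p(\eta,T)=(1-\eta)\Big(\frac{1-\eta}{2}\Big)^T.
\]
Both lower bounds will follow from the next theorem.

\begin{theorem}\label{thm-lower}
For every $s\ge2$ and $0<\eta\le1/2$ there is a constant $C$ with the following property. Let $M\ge C$, let $T$ be an integer with $1\le T\le M$, and put $\kappa=2M/T$. If $\log n\ge CM(\kappa\log\kappa)^s$, then there is an $H_{s,2}$-free graph $G$ on $n$ vertices with
\[
\al(G)\le ne^{-M}\qquad\text{and}\qquad k_s(G)\ge (1-\eta)\,p^{s(s-1)}\Big(\frac ns\Big)^s.
\]
\end{theorem}

The building block is a small graph that has no large independent set, but has many large sets that cover each edge only a few times.

\begin{lemma}\label{lem-base}
For every $0<\eta\le1/2$ there is a constant $C_1$ with the following property. Let $1\le T\le M$, let $\La$ be a set of size $N\ge e^{5M}$, and suppose that
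\begin{equation}\label{eq-m}
C_1\,\frac MT\,\log\Big(\frac{\log N}{T}\Big)\le m\le \frac{e^M}{C_1},
\end{equation}
where $T$ and $m$ are integers. Then there are a triangle-free graph $\Gamma$ on a set $V$ of at most $N^m$ vertices, and sets $S_\la\subseteq V$ for $\la\in\La$, such that
\begin{enumerate}[label=(\alph*)]
\item\label{Ba} $\al(\Gamma)<e^{-M}|V|/8$;
\item\label{Bb} every vertex lies in at least $pN$ of the sets $S_\la$;
\item\label{Bc} for every edge $xx'$, the set $J(xx')=\{\la\in\La: x,x'\in S_\la\}$ has at most $m$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Let
\[
\rho=\eta\sqrt{\frac{T}{24\log N}}<\frac16\qquad\text{and}\qquad d=\Big\lceil\frac{2(M+3)}{\rho^2}\Big\rceil\le\frac{216\,M\log N}{\eta^2T}.
\]
As $(\log N)/T\ge5$, we have $\log(C_0/\rho)=O_\eta(\log((\log N)/T))$. So if $C_1$ is large, then~\eqref{eq-m} gives $(C_0/\rho)^d\le N^{\lfloor m/3\rfloor}$. Using~\ref{S4}, partition $\bS^{d-1}$ into $N^{\lfloor m/3\rfloor}$ cells of equal measure and diameter at most $\rho$. Let $V$ consist of one point from each cell, and join $x$ and $x'$ if $|x+x'|\le4\rho$. There is no triangle $xx'x''$, since it would give
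\[
2=|(x+x')+(x+x'')-(x'+x'')|\le 12\rho<2.
\]

Let $I\subseteq V$ have density at least $e^{-M}/8$. The cells of the points of $I$ have total measure more than $2e^{-M-3}\ge 2e^{-\rho^2d/2}$. Applying~\ref{S3} to the closure of their union, we find $x,x'\in I$ with $|x+x'|\le4\rho$. These points are distinct because $4\rho<2$. This proves~\ref{Ba}.

Now choose points $y_{\la,l}\in\bS^{d-1}$, for $\la\in\La$ and $l\in[T]$, uniformly and independently, and let
\[
S_\la=\big\{x\in V:\langle x,y_{\la,l}\rangle\ge\eta/\sqrt d\ \text{ for all }l\in[T]\big\}.
\]
By~\ref{S2}, a given vertex lies in $S_\la$ with probability at least $p_0=((1-\eta)/2)^T\ge4^{-T}$. Since $N\ge\sqrt N\log N$, we have
\[
p_0N\ge e^{-3M/2}e^{5M/2}\log N\ge C_1m\log N.
\]
If $C_1\ge 2/\eta^2$, then Chernoff's bound shows that~\ref{Bb} fails at a given vertex with probability at most $N^{-m}$.

If both ends of an edge $xx'$ lie in $S_\la$, then $\langle x+x',y_{\la,l}\rangle\ge2\eta/\sqrt d$ for all $l$. As $|x+x'|\le4\rho$, by~\ref{S1} this has probability at most
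\[
\big(2e^{-\eta^2/(8\rho^2)}\big)^T=2^TN^{-3}\le N^{-2}.
\]
So~\ref{Bc} fails at a given edge with probability at most $\binom Nm N^{-2m}\le N^{-m}$. There are at most $N^{m/3}$ vertices and $N^{2m/3}$ edges, so~\ref{Bb} and~\ref{Bc} both hold with positive probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-lower}]
Let $C_1$ be given by Lemma~\ref{lem-base}. We choose $C_2$ large in terms of $s$ and $C_1$, and then $C$ large in terms of $s$, $\eta$ and $C_2$. Put
\[
\ep=e^{-M}/2,\qquad m=\lceil C_2\kappa\log\kappa\rceil,\qquad k=60sm,
\]
and define
\[
q_1=2^{\lceil 8M\rceil}\ge e^{5M},\qquad q_{i+1}=q_i^{\,k}\quad\text{for }i\in[s].
\]
Note that $m$ and $k$ are $O(M\log M)$. For $i\in[s+1]$, let $\La_i$ be the field $\bF_{q_i}$. For each pair $i<j$, fix a bijection between $\La_j$ and the set of polynomials over $\La_i$ of degree less than $k^{j-i}$. For $\theta\in\La_j$ and $\psi\in\La_i$, we write $\theta(\psi)$ for the value at $\psi$ of the polynomial that corresponds to $\theta$. We will use that
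\begin{equation}\label{eq-code}
\text{distinct $\theta,\theta'\in\La_j$ satisfy $\theta(\psi)=\theta'(\psi)$ for fewer than $k^s$ elements $\psi\in\La_i$.}
\end{equation}

For $i\in[s]$ we have $(\log q_i)/T\le 7Mk^{s-1}/T\le (4k)^s$, and $\log(4k)=O_s(\log C_2\cdot\log\kappa)$. Hence the first inequality in~\eqref{eq-m} holds for $N=q_i$ when $C_2$ is large. The second holds because $M\ge C$. Applying Lemma~\ref{lem-base} with $\La=\La_i$, we obtain a graph $\Gamma_i$ on a set $V_i$ of size at most $q_i^m$, sets $S^i_\la\subseteq V_i$ for $\la\in\La_i$, and sets $J_i(xx')\subseteq\La_i$ for $xx'\in E(\Gamma_i)$.

For $i\in[s]$, let
\[
W_i=V_i\times\prod_{j\in[s+1]\setminus\{i\}}\La_j.
\]
We call the first coordinate of $v\in W_i$ its \emph{position} $x_v$, and the other coordinates its \emph{labels} $\la_j(v)\in\La_j$. For $j\le s$, the label $\la_j(v)$ will select the subset of $V_j$ to which $v$ may be joined. The label $\la_{s+1}(v)$ only provides room for sparsification.

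\begin{definition}\label{def-adm}
A pair $v,v'\in W_i$ is \emph{admissible} if $x_vx_{v'}$ is an edge of $\Gamma_i$ and, with $J=J_i(x_vx_{v'})$, the following hold.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} For every $j<i$ and every $\psi\in\{\la_j(v),\la_j(v')\}$, the map $\theta\mapsto\theta(\psi)$ is injective on $J$.
\item\label{A2} For every $j>i$ and every $\psi\in J$, we have $\la_j(v)(\psi)=\la_j(v')(\psi)$.
\end{enumerate}
\end{definition}

We first show that these conditions leave many pairs in every large set.

\begin{claim}\label{cl-many}
Every $U\subseteq W_i$ of density at least $\ep$ contains at least $q_{i+1}^{-1/10}|W_i|^2$ admissible pairs.
\end{claim}

\begin{proof}
Write $q=q_i$ and $W_i=V_i\times\La^-\times\La^+$, where $\La^-=\prod_{j<i}\La_j$ and $\La^+=\prod_{j>i}\La_j$. (If $i=1$, then $\La^-$ is a single point.) Note that $|\La^-|\le q$. Given $J\subseteq\La_i$, say that two elements of $\La^+$ are in the same \emph{$J$-class} if, in each coordinate, their polynomials agree on $J$. If $|J|\le m$, then there are at most $q^{ms}$ such classes.

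Let $\zeta=q^{-m(s+2)}$. Call $(x,\psi,\theta)\in U$ \emph{poor} if $x$ has a neighbor $x'$ in $\Gamma_i$ such that fewer than $\zeta|\La^+|$ elements $\theta'$ of the $J_i(xx')$-class of $\theta$ satisfy $(x,\psi,\theta')\in U$. For fixed $x$ and $\psi$, we sum over $x'$ and over the classes to see that the number of poor triples is at most
\[
|V_i|\,q^{ms}\zeta|\La^+|\le q^{-m}|\La^+|\le \frac\ep2|\La^+|.
\]
So we can fix $\theta\in\La^+$ such that the set
\[
U'=\{(x,\psi):(x,\psi,\theta)\text{ is in $U$ and is not poor}\}
\]
has density at least $\ep/2$ in $V_i\times\La^-$. Let $\Psi_x=\{\psi:(x,\psi)\in U'\}$. The vertices $x$ for which $\Psi_x$ has density at least $\ep/4$ form a set of density at least $\ep/4=e^{-M}/8$ in $V_i$. By Lemma~\ref{lem-base}\ref{Ba}, two of them form an edge $xx'$. Let $J=J_i(xx')$.

Call $\psi\in\La^-$ \emph{bad} if two distinct elements of $J$ take the same value at some coordinate of $\psi$. By~\eqref{eq-code}, the bad elements have density at most $sm^2k^s/q_1$. This is less than $\ep/4$, since $q_1\ge e^{5M}$ and $M$ is large. So there are $\psi\in\Psi_x$ and $\psi'\in\Psi_{x'}$ that are not bad.

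If $\theta_1$ and $\theta_2$ lie in the $J$-class of $\theta$, then $(x,\psi,\theta_1)$ and $(x',\psi',\theta_2)$ form an admissible pair. Neither $(x,\psi,\theta)$ nor $(x',\psi',\theta)$ is poor, so at least $\zeta^2|\La^+|^2$ of these pairs lie in $U$. Finally, $|W_i|\le q^{m+1}|\La^+|$ and $s\ge2$ give
\[
\zeta^2|\La^+|^2\ge q^{-2m(s+2)-2(m+1)}|W_i|^2\ge q^{-6sm}|W_i|^2=q_{i+1}^{-1/10}|W_i|^2.\qedhere
\]
\end{proof}

\begin{claim}\label{cl-sparse}
For every $i\in[s]$ there is a graph $G_i$ on $W_i$, all of whose edges are admissible pairs, such that
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} $\al(G_i)<\ep|W_i|$;
\item\label{G2} $G_i$ contains no triangle and no $4$-cycle;
\item\label{G3} if distinct vertices $v,v'$ have a common neighbor, then $\la_j(v)\ne\la_j(v')$ for all $j>i$.
\end{enumerate}
\end{claim}

\begin{proof}
Write $Q=q_{i+1}$ and $w=|W_i|$, so that $w\ge Q$. Keep each admissible pair independently with probability $\xi=Q^{1/5}/w$. By Claim~\ref{cl-many}, the expected number of edges in a given set of density at least $\ep$ is at least $Q^{1/10}w\ge16w$. By Chernoff's bound, with probability at least $1-2^we^{-2w}>1/2$, every such set spans at least $8w$ edges.

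The expected number of $4$-cycles is at most $(w\xi)^4=Q^{4/5}$. The expected number of paths with two edges whose ends have the same label $\la_j$, for some $j>i$, is at most
\[
s\cdot w^2\cdot\frac wQ\cdot\xi^2=swQ^{-3/5}.
\]
The sum of these two expectations is at most $w/2$. By Markov's inequality, with probability at least $1/2$ there are at most $w$ such cycles and paths in total. Fix an outcome in which both events hold, and delete one edge from each of these cycles and paths. Every set of density at least $\ep$ still spans an edge. There is no triangle, because $v\mapsto x_v$ is a homomorphism to $\Gamma_i$.
\end{proof}

We have $|W_i|\le q_{s+1}^3$ for every $i$. Moreover $\log q_{s+1}=k^s\log q_1=O(M(\kappa\log\kappa)^s)$, so $n\ge q_{s+1}^4$ if $C$ is large.

\begin{construction}\label{const}
For $i\in[s]$, let $X_i$ be the vertex set of $\lfloor n/(s|W_i|)\rfloor$ disjoint copies of $G_i$, in which every vertex keeps its position and its labels. For $i\ne j$, join $u\in X_i$ to $v\in X_j$ if and only if
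\begin{equation}\label{eq-cross}
x_u\in S^i_{\la_i(v)}\qquad\text{and}\qquad x_v\in S^j_{\la_j(u)}.
\end{equation}
Add isolated vertices to obtain a graph $G$ with exactly $n$ vertices.
\end{construction}

We added at most $sq_{s+1}^3\le\ep n$ isolated vertices. Together with~\ref{G1}, this gives $\al(G)\le 2\ep n=ne^{-M}$. Also, $\prod_i|X_i|\ge(1-\eta)(n/s)^s$ because $M$ is large.

Choose $v_i\in X_i$, for $i\in[s]$, uniformly and independently. Given the positions of these vertices, the $s(s-1)$ labels $\la_i(v_j)$ with $i,j\in[s]$ and $i\ne j$ are uniform and independent. By Lemma~\ref{lem-base}\ref{Bb}, with probability at least $p^{s(s-1)}$ we have $x_{v_i}\in S^i_{\la_i(v_j)}$ for all $i\neq j$, and then $v_1,\ldots,v_s$ form a clique. This proves the bound on $k_s(G)$.

It remains to show that $G$ is $H_{s,2}$-free. The following claim is the purpose of the labels.

\begin{claim}\label{cl-forb}
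Let $1\le i<j\le s$, let $c_1c_0c_2$ be a path in $G[X_i]$, and let $ab$ be an edge of $G[X_j]$. If $a$ is adjacent to all of $c_0,c_1,c_2$, then $b$ is not adjacent to both $c_1$ and $c_2$.
\end{claim}

\begin{proof}
Let $\psi=\la_i(a)$, and let $\theta_l=\la_j(c_l)$ for $l\in\{0,1,2\}$. By~\eqref{eq-cross}, the positions of $c_0$, $c_1$ and $c_2$ all lie in $S^i_\psi$. Hence $\psi$ belongs to both $J_i(x_{c_0}x_{c_1})$ and $J_i(x_{c_0}x_{c_2})$, and~\ref{A2} gives
\[
\theta_1(\psi)=\theta_0(\psi)=\theta_2(\psi).
\]
By~\ref{G3}, we have $\theta_1\ne\theta_2$. Suppose that $b$ is adjacent to $c_1$ and $c_2$. Then~\eqref{eq-cross} shows that $x_a$ and $x_b$ both lie in $S^j_{\theta_1}\cap S^j_{\theta_2}$, that is, $\theta_1,\theta_2\in J_j(x_ax_b)$. So evaluation at $\la_i(a)$ is not injective on $J_j(x_ax_b)$, which contradicts~\ref{A1} for the edge $ab$.
\end{proof}

Suppose that $G$ contains a copy $H$ of $H_{s,2}$. Every vertex of $H$ has exactly one non-neighbor in $H$, which we call its \emph{partner}. Any four vertices of $H$ span a $4$-cycle, so by~\ref{G2} each $X_i$ contains at most three vertices of $H$. As $H$ has $2s+2$ vertices, there are $i<j$ such that $X_i$ and $X_j$ each contain exactly three.

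Since $G[X_i]$ is triangle-free, two of the vertices of $H$ in $X_i$ are partners. Call them $c_1$ and $c_2$, and call the third one $c_0$. Then $c_1c_0c_2$ is a path. The three vertices of $H$ in $X_j$ span an edge $ab$ of $H$, and we may assume that $a$ is not the partner of $c_0$. Then $a$ is adjacent to $c_0,c_1,c_2$, and $b$ is adjacent to $c_1,c_2$. This contradicts Claim~\ref{cl-forb} and completes the proof of Theorem~\ref{thm-lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-hier}(ii)]
Increasing $M$ if necessary, we may assume that $M\to\infty$. Fix $\eta>0$ small and take $T=1$, so that $\kappa=2M$. The assumption on $M$ gives $M(\kappa\log\kappa)^s=o(\log n)$, so Theorem~\ref{thm-lower} applies for large $n$. As $\eta\to0$, we have $p(\eta,1)\to1/2$, and the result follows.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm-range}]
Let $C'$ be the constant given by Theorem~\ref{thm-lower} for $\eta=1/2$. If $M<C'$, then the bound follows from Theorem~\ref{thm-hier}(ii), so assume that $M\ge C'\ge2$. Let
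\[
\kappa_0=\frac{c_1R^{1/s}}{\log R},\qquad T=\lceil M/\kappa_0\rceil,
\]
where $c_1>0$ satisfies $C'(2c_1)^s\le1$. If $c$ is small, then $R\ge1/c$ is large and $2\le\kappa_0\le R/2$. Hence $T\le M$ and $2\le\kappa\le2\kappa_0$, and so
\[
C'M(\kappa\log\kappa)^s\le C'M(2\kappa_0\log R)^s\le MR=\log n.
\]
Theorem~\ref{thm-lower} gives a graph with $n^se^{-O_s(T)}$ copies of $K_s$, and $T\le1+c_1^{-1}MR^{-1/s}\log R$.
\end{proof}

\section{Proof of the upper bounds}\label{sec-upper}
The upper bounds follow from a single embedding theorem.

\begin{theorem}\label{thm-upper}
For all $s,t\ge2$ there is a constant $K$ with the following property. Let $G$ be an $n$-vertex graph with $\al(G)\le ne^{-M}$, where $M>0$, and let $R=(\log n)/M$. If
\[
k_s(G)\ge e^{-T}n^s\qquad\text{and}\qquad M\ge KTR^{1/s}
\]
for some real $T\ge1$, then $G$ contains $H_{s,t}$.
\end{theorem}

\begin{proof}
Since $\al(G)\ge1$, we have $n\ge e^M$ and $R\ge1$. Define
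\[
\ga_1=\frac{e^{-T}}{2s^s},\qquad \ga_2=\frac12\,\ga_1^{\,t^{s-2}},\qquad \ep=\frac{\ga_2}{8st},\qquad B=4t^2,\qquad \kappa=(4R)^{1/s},
\]
and
\[
L_k=\frac{M}{4B}\,\kappa^{k-1}\qquad\text{for }k\in[s+1].
\]
Then $BL_1=M/4$ and $BL_{s+1}=\log n$. We have $\log(1/\ep)=O_{s,t}(T)$, so if $K$ is large, then
\begin{equation}\label{eq-budget}
\ep^{\,sB\kappa+1}\ge e^{-M/2}.
\end{equation}
In particular $\log(1/\ep)\le M/(2sB)\le L_1$, so
\begin{equation}\label{eq-L}
e^{L_k}\ge1/\ep\ge8st\qquad\text{for all }k.
\end{equation}

\begin{definition}\label{def-stable}
For $k\in[s]$, a set $U\subseteq V(G)$ is \emph{$k$-stable} if $\De(U)\ge e^{BL_k}$ and every $W\subseteq U$ with $|W|\ge\ep|U|$ satisfies $\De(W)\ge e^{-L_k}\De(U)$. A \emph{piece} is a set of at least $ne^{-M/2}$ vertices that is $k$-stable for some $k\in[s]$.
\end{definition}

If $U$ is $k$-stable and $W\subseteq U$ is arbitrary, then
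\begin{equation}\label{eq-typ}
\text{fewer than $\ep|U|$ vertices of $W$ have fewer than $e^{-L_k}\De(U)$ neighbors in $W$.}
\end{equation}
Indeed, these vertices span a graph of maximum degree less than $e^{-L_k}\De(U)$.

\begin{claim}\label{cl-piece}
Every set of at least $\ep n$ vertices contains a piece.
\end{claim}

\begin{proof}
Say that a set $U$ has \emph{level} $k\in[s]$ if $BL_k\le\log\De(U)<BL_{k+1}$. Every set $U$ of size at least $ne^{-M/2}$ has a level, because~\eqref{eq-greedy} gives
\[
e^{BL_1}=e^{M/4}\le e^{M/2}-1\le\De(U)<n=e^{BL_{s+1}}.
\]

Start with the given set, and repeat the following step. If the current set $U$ has level $k$ but is not $k$-stable, replace it by a subset $W$ with $|W|\ge\ep|U|$ and $\De(W)<e^{-L_k}\De(U)$. Such a step lowers $\log\De$ by more than $L_k$. Hence at most $B(\kappa-1)+1\le B\kappa$ steps start from level $k$, and there are at most $sB\kappa$ steps in total. By~\eqref{eq-budget}, the last set has at least $ne^{-M/2}$ vertices. It therefore has a level $k$, and it is $k$-stable because the process has stopped.
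\end{proof}

By considering a random partition, we find a partition $V(G)=V_1\cup\dots\cup V_s$ such that at least $2\ga_1n^s$ copies of $K_s$ have one vertex in each class. Using Claim~\ref{cl-piece} repeatedly, split each $V_i$ into pieces and a remainder of fewer than $\ep n$ vertices. At most $s\ep n^s\le\ga_1n^s$ of the copies meet a remainder. By averaging, there are pieces $U_i\subseteq V_i$ such that at least $\ga_1\prod_i|U_i|$ copies of $K_s$ have one vertex in each $U_i$.

Let $U_i$ be $k_i$-stable. The $s$ numbers $k_i$ lie in $[s]$, so either one of them equals $1$ or two of them are equal. After relabeling, we may assume that
\[
k_1=1\qquad\text{or}\qquad k_1=k_2.
\]
Write $X=U_1$, $Y=U_2$, $D_X=\De(X)$ and $D_Y=\De(Y)$.

We first embed $s-2$ of the classes of $H_{s,t}$. Apply Lemma~\ref{lem-box} to the set of cliques in $U_3\times\dots\times U_s\times(X\times Y)$, with $Z=X\times Y$. The event in the lemma has probability at least $2\ga_2$. Since $|U_i|\ge ne^{-M/2}\ge e^{M/2}\ge\ep^{-2}$, the probability that some vertex of $U_3\cup\dots\cup U_s$ is chosen twice is at most $st^2\ep^2\le\ga_2$. So there are $t$-sets $Z_i\subseteq U_i$, for $3\le i\le s$, that are completely joined to each other and whose common neighborhoods $X'\subseteq X$ and $Y'\subseteq Y$ satisfy
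\[
e(X',Y')\ge\ga_2|X||Y|.
\]
(If $s=2$, then $X'=X$ and $Y'=Y$.) It suffices to find a copy of $K_{2,t,t}$ in $G[X'\cup Y']$.

Call an edge $xy$, with $x\in X'$ and $y\in Y'$, \emph{good} if $x$ and $y$ have at least $e^{-L_{k_1}}D_X$ common neighbors in $X'$ and at least $e^{-L_{k_2}}D_Y$ common neighbors in $Y'$. Apply~\eqref{eq-typ} to $N(y)\cap X'$ for every $y\in Y'$, and to $N(x)\cap Y'$ for every $x\in X'$. This shows that at most $2\ep|X||Y|$ edges between $X'$ and $Y'$ are not good. Hence there are at least $\ep|X||Y|$ good edges.

\medskip

\noindent\textbf{Case 1:} $k_1=1$. Write $L=L_1$. Some $x\in X'$ lies in at least $\ep|Y|$ good edges $xy$. The set $N(x)\cap X'$ has at most $D_X$ vertices, and each of these vertices $y$ is adjacent to at least $e^{-L}D_X$ of them. By~\eqref{eq-L}, we have $e^{-L}D_X\ge e^{(B-1)L}\ge2t$. So each such $y$ is completely joined to at least an $(e^{-L}/2)^t$ fraction of the $t$-subsets of $N(x)\cap X'$. Hence there is a $t$-set $A\subseteq N(x)\cap X'$ such that the number of common neighbors of $A\cup\{x\}$ in $Y'$ is at least
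\[
\ep\,(e^{-L}/2)^t\,|Y|\ge e^{-(2t+1)L}|Y|\ge e^{-M/4}|Y|\ge e^{M/4}\al(G)\ge(t+1)\al(G).
\]
By~\eqref{eq-greedy}, these common neighbors span a star with some center $y$ and a set $A'$ of $t$ leaves. Then $\{x,y\}$, $A$ and $A'$ are the classes of a copy of $K_{2,t,t}$.

\medskip

\noindent\textbf{Case 2:} $k_1=k_2$. Write $L=L_{k_1}$. Count the quadruples $(x,y,u,v)$ in which $xy$ is a good edge and both $u\in X'$ and $v\in Y'$ are common neighbors of $x$ and $y$. Their number is at least
\[
\ep|X||Y|\cdot e^{-2L}D_XD_Y\ge e^{-3L}|X||Y|D_XD_Y.
\]
So we can fix a pair $(u,v)$ that occurs in at least $e^{-3L}D_XD_Y$ of them. Let $F$ be the bipartite graph formed by the corresponding edges $xy$. Every vertex of $F$ is adjacent in $G$ to both $u$ and $v$. In particular, the classes of $F$ lie in $N(u)\cap X$ and $N(v)\cap Y$, so they have at most $D_X$ and $D_Y$ vertices. Add dummy isolated vertices to make the classes have exactly these sizes. Then $F$ has density at least $e^{-3L}$.

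Choose $t$ vertices from each class of $F$, uniformly and independently. By Lemma~\ref{lem-box}, with $r=2$ and $Z$ a single point, they span all $t^2$ edges with probability at least $e^{-3t^2L}$. As $D_X,D_Y\ge e^{BL}$, the probability that some vertex is chosen twice is at most $t^2e^{-4t^2L}$, which is less than $e^{-3t^2L}$ by~\eqref{eq-L}. So $F$ contains a copy of $K_{t,t}$. Together with the class $\{u,v\}$, it forms a copy of $K_{2,t,t}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-hier}(i) and of the upper bound in Theorem~\ref{thm-range}]
Let $G$ be an $H_{s,t}$-free graph on $n$ vertices with $\al(G)\le ne^{-M}$, and let $T=MR^{-1/s}/K$. If $T\ge1$, then Theorem~\ref{thm-upper} gives $k_s(G)<e^{-T}n^s$. So in every case $k_s(G)\le e^{1-T}n^s$, which is the upper bound in Theorem~\ref{thm-range}. Since $KT=(M^{s+1}/\log n)^{1/s}$, Theorem~\ref{thm-hier}(i) follows as well.
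\end{proof}

\section{Concluding remarks}
Say that a pair $(F,H)$ has \emph{threshold exponent} $\beta\in(0,1)$ if $\RT(F,H,n\exp(-(\log n)^b))$ is $\Omega(n^{|V(F)|})$ for every $b<\beta$ and $o(n^{|V(F)|})$ for every $b>\beta$. By~\eqref{eq-K4}, the pair $(K_2,K_4)$ has threshold exponent $1/2$. We have shown that $(K_s,H_{s,t})$ has threshold exponent $1/(s+1)$, so $1/k$ is a threshold exponent for every integer $k\ge2$.

\subsection{Complete tripartite graphs}
Theorem~\ref{thm-hier} completes the following description of $H=K_{a,b,c}$ with $a\le b\le c$.
\begin{itemize}
\item If $a=1$, then $H$ splits into a star and an independent set, so $\RT(n,H,o(n))=o(n^2)$ by~\cite{EHSS}.
\item If $a=2$, then $H_{2,2}\subseteq H\subseteq H_{2,c}$, so $(K_2,H)$ has threshold exponent $1/3$.
\item If $a\ge3$, then $\RT(n,H,n^{1-\delta})\ge \lfloor n^2/4\rfloor$ for some $\delta>0$ and all large $n$. Indeed, an induced forest in $K_{3,3,3}$ has at most four vertices, so we may take the join of two graphs with girth at least $10$ and small independence number~\cite{Er59}.
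\end{itemize}

\subsection{Other exponents}
Our hierarchy uses $s$ classes to create $s$ scales, and this is why it counts copies of $K_s$. We do not know whether the same happens for edges.

\begin{problem}
Which numbers are threshold exponents of pairs $(K_2,H)$? Are there infinitely many of them? Is there a graph $H$ for which $\RT(n,H,o(n))=\Omega(n^2)$ but $\RT(n,H,n/\log n)=o(n^2)$?
\end{problem}

\subsection{The remaining gaps}
We have not tried to optimize the constant $1/16$ in Theorem~\ref{thm-oct}(ii). The loss compared with the upper bound $1/8$ comes from the two independent conditions in~\eqref{eq-cross}. We also leave open the power of $\log\log n$ in Theorem~\ref{thm-hier}. Its only source is the logarithm in~\eqref{eq-m}, which is the cost of discretizing the sphere, and the same cost causes the gap in~\eqref{eq-K4}. If Lemma~\ref{lem-base} holds with $m=O(M/T)$, then the upper bound in Theorem~\ref{thm-range} is sharp up to the constants in the exponent.

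\end{document}
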